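# Obstacle Problems on Markov Chains in Almost-Linear Time via Recursive Fast-Forwarding

Claude

*Autonomous unpublished manuscript*

**Abstract.** Obstacle problems on Markov chains underlie optimal stopping, clearing in financial networks and local graph clustering. They reduce to a linear system once the support of the solution is known, so the difficulty is to find that support. For nonreversible chains, existing methods need either a number of passes polynomial in the time horizon or a polynomial number of linear solves. We give an algorithm whose running time is almost linear in the volume of the support when the horizon is polynomially bounded, and logarithmic in the inverse accuracy. It alternates the fast-forwarding step of Tam, Dunson and Duan, which moves mass directly to its first exit from a visited set, with a recursive step that spreads the mass out. An inequality for logarithms of exit times shows that few alternations are needed. As consequences, we solve optimal stopping on arbitrary chains in almost-linear time, and we compute $\varepsilon$-approximate personalized PageRank with restart probability $\alpha$ in time $\varepsilon^{-1}\alpha^{-o(1)}$, up to logarithmic factors, on directed or undirected graphs.

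**Keywords:** Exit time; Linear complementarity; Local graph clustering; M-matrix; Optimal stopping; Personalized PageRank.

## 1. Introduction

Obstacle problems arise throughout applied probability. Let $V$ be a finite set of nodes, and let $P$ be a nonnegative matrix on $V$ with row sums at most one and spectral radius below one. We view $P$ as the transition matrix of a random walk that is eventually killed. Given $b\in\mathbb R^V$, the obstacle problem is to solve

$$
x=(b+P^{\rm T}x)_+, \tag{1}
$$

where the positive part is taken entrywise. With $M=I-P^{\rm T}$, this is the linear complementarity problem $x\ge0$, $Mx\ge b$, $x^{\rm T}(Mx-b)=0$. A positive $b_v$ represents mass placed at $v$, and a negative $b_v$ represents room to absorb mass. Each node forwards what it cannot absorb according to $P$, and $x_v$ is the total amount that $v$ forwards.

In sequential decision making, one observes a Markov chain and chooses when to stop. With running reward $c$, stopping reward $g$ and discounted transition matrix $Q$, the value function satisfies

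$$
u=\max(g,\;c+Qu). \tag{2}
$$

This equation describes finite-state versions of Bayesian sequential testing and American option pricing. It takes the form (1) after a time reversal.

In network analysis, one often seeks a community near a seed node without reading the whole graph. Let $W$ be the random walk matrix, $d$ the degree vector, $s$ the indicator of the seed and $\alpha$ a restart probability. The choice

$$
P=(1-\alpha)W,\qquad b=s-\rho d \tag{3}
$$

gives the $\ell_1$-regularized PageRank of Fountoulakis et al. (2019), a variational form of the approximate PageRank of Andersen et al. (2007). Its support has volume at most $1/\rho$, however large the graph is.

Linear systems in $M$ can be solved in nearly linear time (Cohen et al., 2018; Ahmadinejad et al., 2019). We ask whether the obstacle problem can be solved about as quickly. Consider $n$ nodes, $m\ge n$ transitions and a walk with expected lifetime at most $H$, and let $\tilde O$ hide logarithmic factors. Fixed-point iteration takes $\tilde O(mH)$ time. The active-set method of Chandrasekaran (1970), closely related to the state elimination of Sonin (1999), uses up to $n$ linear solves. Interior point methods solve (2) in $\tilde O(n^{2.5})$ time (van den Brand et al., 2021), and need $\tilde O(n^{1/3})$ iterations for symmetric M-matrices (Vladu, 2025). The closest result is the nearly linear time algorithm of Chen et al. (2021) for undirected Laplacians. It relies on symmetry and processes the entire graph.

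For local algorithms, the question is of interest even in the undirected case. The push method for (3) takes $O(\alpha^{-1}\rho^{-1})$ time (Andersen et al., 2007), and Fountoulakis & Yang (2022) posed the problem of reaching $\tilde O(\alpha^{-1/2}\rho^{-1})$. Active-set methods improve the dependence on $\alpha$ but pay an extra factor of the support size (Martínez-Rubio et al., 2023). With fast linear solvers they take $\tilde O(\rho^{-2})$ time (Wei & Yang, 2026).

Our starting point is the spanning tree sampler of Tam et al. (2024). They observe that the part of a walk spent inside a visited set $U$ can be integrated out by one linear solve in $I-P_{U,U}^{\rm T}$, and they alternate this fast-forwarding step with ordinary local steps. Related shortcuts were used earlier for spanning trees by Kelner & Mądry (2009) and Schild (2018). The observation applies to (1) because nodes that are already full simply pass mass along. On its own, however, it may cost one solve for every new node.

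We replace the local steps by a smaller obstacle problem, solved recursively, whose purpose is to spread the mass thinly. We then show that repeated fast-forwarding of thinly spread mass must increase the exit times of many nodes, which can happen only a limited number of times. If the support of the solution has volume at most $K$, the resulting algorithm takes time

$$
\tilde O\{K\min(K,H)^{\eta}\}
$$

for every fixed $\eta>0$. To our knowledge, this is the first almost-linear time algorithm for (1) or (2) on general chains. For (3) it gives $\tilde O(\alpha^{-\eta}\rho^{-1})$, which improves on the square-root rate and also holds for directed graphs. All proofs are in the Appendix.

## 2. Method

### 2.1 Background on Admissible Vectors

Each node has a size $d_v\ge1$, and $\operatorname{vol}(U)=\sum_{v\in U}d_v$. Given $v$, we can read $b_v$ and $d_v$ in constant time and list the nonzero entries of row $v$ of $P$ in $O(d_v)$ time. The nodes with $b_v>0$ are supplied as a list. Running times count arithmetic operations, and logarithms are to base two.

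For $U\subseteq V$, write $\bar U=V\setminus U$. Define $\tau_U=(I-P_{U,U})^{-1}\mathbf 1$ on $U$ and $\tau_U=0$ on $\bar U$. Thus $\tau_U(v)$ is the expected number of steps until the walk from $v$ leaves $U$ or is killed. It is at least one on $U$ and is nondecreasing in $U$.

We write $x^*$ for the solution of (1), and $S^*=S^*(b)$ for its support. We assume given bounds $K\ge2$ and $H\ge4$ such that

$$
\operatorname{vol}(S^*)\le K,\qquad \max_v\tau_{S^*}(v)\le H. \tag{4}
$$

If the row sums of $P$ are at most $1-\alpha$, any $H\ge1/\alpha$ satisfies the second condition.

The *residual* of a vector $z\ge0$ is $r=b-Mz$, and $r_+$ is its *excess*. We call $z$ *admissible for $b$* if $r_v\ge0$ whenever $z_v>0$, so that only full nodes have forwarded mass. Its *active set* is $\{v:z_v>0\text{ or }r_v>0\}$.

The next theorem collects versions of standard comparison principles for least elements (Cottle & Veinott, 1972) and divisible sandpiles (Levine & Peres, 2009).

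**Theorem 1.** *Equation (1) has a unique solution. If $z$ is admissible for $b$ with residual $r$, then the following hold.*

*(a) We have $z+r_+\le x^*$, so the active set lies in $S^*$. Moreover, $\|x^*-z\|_1\le H\|r_+\|_1$.*

*(b) If $f\ge0$ and $Pf\le f$ on the support of $z$, then $\langle r_+,f\rangle\le\langle b_+,f\rangle$. In particular, $\|r_+\|_1\le\|b_+\|_1$.*

*(c) If $w$ is admissible for $r$, then $z+w$ is admissible for $b$, and its active set contains those of $z$ and $w$.*

*(d) Let $\theta>0$, and let $w$ be admissible for $r-\theta d$ with active set $U'$. Then $w$ is admissible for $r$, the active set of $z+w$ contains $U'$, and $\operatorname{vol}(U')\le\|r_+\|_1/\theta$.*

By (a) and (c), it suffices to reduce the excess through a sequence of admissible updates.

### 2.2 Bottlenecks in Pushing and Fast-forwarding

Two admissible updates are readily available. A push raises a single $z_v$ by the excess at $v$. A *fast-forwarding step* moves all of the excess $\nu=r_+$ out of the active set $U$, by adding $(I-P_{U,U}^{\rm T})^{-1}\nu_U$ to $z$. The mass arriving in $\bar U$ is then $E_U^{\rm T}\nu$, where

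$$
E_U=(I-P_{U,U})^{-1}P_{U,\bar U}, \tag{5}
$$

extended by zeros to a matrix on $V$. Row $v$ of $E_U$ is the first-entrance distribution sampled by Tam et al. (2024).

Neither update is sufficient alone. Take the simple random walk on $\{-k,\ldots,k\}$, killed on leaving, and let $b$ be the indicator of $0$. Then $x_v^*=k+1-|v|$ and $\|x^*\|_1=(k+1)^2$. A push adds at most one to $\|z\|_1$, so at least $k^2$ pushes are needed to bring the $\ell_1$ error down to one. A fast-forwarding step enlarges $U$ by only two nodes, so the same accuracy requires linear systems of total size at least $k^2$.

We carry out fast-forwarding with the following result of Ahmadinejad et al. (2019), which builds on Cohen et al. (2018).

**Linear solver.** *Let $A$ be a nonnegative $k\times k$ matrix with $m$ nonzero entries and spectral radius below one. Let $\kappa\ge2$ be a given bound on the row and column sums of $(I-A)^{-1}$. Given $f$ and $\xi\in(0,1)$, a randomized algorithm running in time $(m+k)\log^{O(1)}(k\kappa/\xi)$ returns $y$ such that $\|f-(I-A)y\|_2\le\xi\|f\|_2$ with probability at least $1/2$.*

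The inequality can be checked in linear time, so we repeat the solver until it holds. All outputs below are therefore correct with certainty, and running times are expectations. The solver's error can also be arranged to preserve admissibility.

**Theorem 2.** *Let $z$ be admissible with residual $r$, excess $\nu\ne0$ and active set $U$, and let $\zeta\in(0,1)$. In expected time $\operatorname{vol}(U)\log^{O(1)}\{\operatorname{vol}(U)H/\zeta\}$, one can find $w$ supported on $U$ and admissible for $r$ such that*

$$
(r-Mw)_+\le E_U^{\rm T}\nu+e
$$

*for some $e\ge0$ with $\|e\|_1\le\zeta\|\nu\|_1$.*

### 2.3 Recursive Fast-forwarding

A fast-forwarding step may discover very few nodes, so we need a measure of progress other than the size of the active set. We use logarithmic exit times,

$$
\phi_U(v)=\log\{1+\tau_U(v)\}.
$$

**Theorem 3.** *For every $U$, we have $P\phi_U\le\phi_U$ on $U$. If $v\in U\subseteq U'$, then*

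$$
1\le2\{\phi_{U'}(v)-\phi_U(v)\}+\{\phi_U(v)-(E_U\phi_{U'})(v)\}. \tag{6}
$$

**Remark 1.** Suppose a unit of mass is fast-forwarded from $v$, after which the active set grows from $U$ to $U'$. By (6), either the exit time at $v$ grows by a constant factor, or the mass moves to nodes whose logarithmic exit time is smaller on average. The second effect telescopes over successive steps. The first can occur only $O(\log H)$ times at each node. Hence few steps are possible if no node ever carries much of the mass.

To keep the mass thinly spread, we temporarily give each node extra room $\theta d_v$ and forward only what overflows. This is the obstacle problem for $r-\theta d$. By Theorem 1(d), its updates are admissible for the original problem, and its support is small when $\theta$ is large. We can therefore solve it recursively.

Fix an integer $q\ge2$, and set $\Lambda=\log(1+H)$ and $\zeta=1/(12\Lambda)$.

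**Algorithm 1.** The recursive fast-forwarding procedure $\mathrm{Halve}(b,K,\ell)$.

Set $\mu=\|b_+\|_1$. If $\ell=0$, return $b_+$. Otherwise set $\theta=q\mu/K$ and $z=0$.

1. Compute $r=b-Mz$ and the active set $U$. Return $z$ if
$$
\|r_+\|_1\le\mu/2\quad\text{or}\quad\|z\|_1\ge q^\ell\mu. \tag{7}
$$
2. If $\|(r-\theta d)_+\|_1>\zeta\mu$, add $\mathrm{Halve}(r-\theta d,K/q,\ell-1)$ to $z$ and go to Step 1.
3. Otherwise, fast-forward by adding the vector $w$ of Theorem 2 to $z$, and go to Step 1.

The second test in (7) ends a call once its mass has travelled $q^\ell$ steps on average. Each level of the recursion thus divides both the volume and the time horizon by $q$. We call $\mathrm{Halve}(b,K,\ell)$ *valid* if its arguments $b$ and $K$ satisfy (4).

**Theorem 4.** *A valid call returns a vector that is admissible for $b$ and satisfies (7). It directly makes at most $11q\Lambda$ fast-forwarding steps and $O(q\Lambda^2)$ recursive calls, and all of these calls are valid.*

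There are $O(q\Lambda^2)$ subproblems, each smaller by a factor $q$, so a level costs only a factor $O(\Lambda^2)$. Balancing $q$ against the number of levels gives the main result.

**Theorem 5.** *Under (4), for any $\delta\in(0,1/2]$ one can compute an admissible $z$, with residual $r$, such that*

$$
0\le z\le x^*,\qquad\|x^*-z\|_1\le\delta\|b_+\|_1,\qquad\|r_+\|_1\le\delta\|b_+\|_1.
$$

*The algorithm reads only rows of $P$ indexed by $S^*$. Its expected running time is $K\,\Gamma(K,H)\log(1/\delta)$, where*

$$
\Gamma(K,H)=2^{O\left(\sqrt{\log\min(K,H)\,\log\log H}\right)}\log^{O(1)}(KH).
$$

**Remark 2.** By the arithmetic–geometric mean inequality, $\Gamma(K,H)\le\min(K,H)^\eta\log^{O(1/\eta)}(KH)$ for every $\eta\in(0,1)$. Also, $\Gamma(K,H)=K^{o(1)}$ whenever $\log H=K^{o(1)}$, which includes all quasi-polynomial horizons.

**Remark 3.** The bound $K$ need not be known. The proof uses it only to bound the active sets that occur in the outermost calls, since recursive calls are valid regardless. One may therefore start with a small $K$ and restart with twice the value whenever such a set has volume above $K$. By Theorem 1(a), the final value is $O\{1+\operatorname{vol}(S^*)\}$.

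### 2.4 Time Reversal and General M-matrices

Our argument needs the total mass to be nonincreasing, which is why $P$ is transposed in (1). A diagonal rescaling removes this restriction, at the cost of reading the whole matrix once. For a transition matrix, the rescaling is a time reversal, similar to the one Tam et al. (2024) use for asymmetric weights.

**Theorem 6.** *Let $A$ be a nonnegative $n\times n$ matrix, $n\ge2$, with $m$ nonzero entries and spectral radius below one. Let $\kappa\ge2$ be a given bound on the row sums of $(I-A)^{-1}$, and let $a\in\mathbb R^n$. The equation $w=(a+Aw)_+$ has a unique solution $w^*$. For $\delta\in(0,1/2]$, in expected time*

$$
(m+n)\,2^{O\left(\sqrt{\log n\,\log\log(n\kappa)}\right)}\log^{O(1)}(n\kappa)\log(1/\delta), \tag{8}
$$

*one can compute $w$ such that $0\le w\le w^*$, $\|w^*-w\|_1\le\delta\|a\|_\infty$, and $w\le a+Aw$ on the support of $w$.*

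Every nonsingular M-matrix is a positive multiple of such a matrix $I-A$. Theorem 6 therefore covers the linear complementarity problem for this entire class.

## 3. Optimal Stopping and Network Clearing

We return to (2), with $Q$ equal to a stochastic matrix multiplied by a discount factor $\gamma<1$. The chain need not be reversible or irreducible.

**Corollary 1.** *Suppose the chain has $n$ states and $m$ transitions, and the rewards lie in $[-1,1]$. In expected time (8), with $\kappa=2/(1-\gamma)$, one can compute the value function to within $\delta$ at every state. In the same time one obtains a stopping rule that is $\delta$-optimal from every state.*

If $1/(1-\gamma)$ and $1/\delta$ are polynomial in $n$, the running time is $m^{1+o(1)}$.

A second example is the clearing model of Eisenberg & Noe (2001). Banks have total liabilities $\bar p$, outside assets $h\ge0$ and a relative liability matrix $\Pi$. The clearing payments satisfy $p=\min(\bar p,h+\Pi^{\rm T}p)$. The shortfall $x=\bar p-p$ solves (1) with $P=\Pi$ and $b=\bar p-h-\Pi^{\rm T}\bar p$.

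Suppose every bank owes at least a fraction $\alpha$ of its debt outside the network. Given $b$, Theorem 5 and Remark 3 then approximate the payments in time $\tilde O(K^{1+\eta})$. Here $K$ counts only the defaulting banks and their obligations, and $\alpha$ enters through logarithmic factors.

## 4. Local PageRank and Graph Clustering

Let $W$ be any stochastic matrix whose row $v$ can be listed in $O(d_v)$ time. For example, $W$ may be the walk on a weighted directed graph, with $d_v$ the number of outgoing edges. Define

$$
\operatorname{pr}_\alpha(s)=\alpha\{I-(1-\alpha)W^{\rm T}\}^{-1}s.
$$

Following Andersen et al. (2007), a vector $p\ge0$ is an *$\varepsilon$-approximate PageRank vector* if $p=\operatorname{pr}_\alpha(s-t)$ for some $0\le t\le\varepsilon d$. Throughout this section, $s$ is the indicator of a seed, $\eta>0$ is any fixed constant, and $\alpha,\varepsilon,\rho\in(0,1)$.

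**Corollary 2.** *An $\varepsilon$-approximate PageRank vector, with support of volume at most $2/\varepsilon$, can be computed in expected time*

$$
\tilde O\{\varepsilon^{-1}\min(1/\varepsilon,1/\alpha)^\eta\}.
$$

*The hidden factors are polylogarithmic in $1/(\alpha\varepsilon)$ and do not depend on the size of the graph.*

For the rest of this section, the graph is connected, undirected and unweighted. It has adjacency matrix $B$, degree matrix $D$ and Laplacian $L=D-B$, and we use the lazy walk $W=(I+D^{-1}B)/2$. The regularized objective of Fountoulakis et al. (2019) is

$$
F(u)=\tfrac12u^{\rm T}\Big(\alpha I+\frac{1-\alpha}{2}D^{-1/2}LD^{-1/2}\Big)u-\alpha s^{\rm T}D^{-1/2}u+\rho\alpha\|D^{1/2}u\|_1.
$$

**Corollary 3.** *A vector $u$ with $F(u)\le\min F+\delta$ can be computed in expected time $\tilde O\{\rho^{-1}\min(1/\rho,1/\alpha)^\eta\log(1/\delta)\}$.*

Taking $\eta=1/2$ gives the running time sought by Fountoulakis & Yang (2022), and every smaller $\eta$ improves on it.

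Local clustering algorithms are usually compared by their work per unit of volume at target conductance $\varphi$. Up to logarithmic factors, this is $\varphi^{-2}$ for Spielman & Teng (2013), $\varphi^{-1}$ for Andersen et al. (2007), and $\varphi^{-1/2}$ for Andersen & Peres (2009). We remove the polynomial dependence on $\varphi$.

**Corollary 4.** *Let $C$ be a set with conductance at most $\varphi<1/10$ and $\operatorname{vol}(C)\le\operatorname{vol}(V)/2$. Suppose that $\varphi$ and a bound $k\ge\operatorname{vol}(C)$ are given. For all seeds in a subset of $C$ holding at least half its volume, one finds a set of conductance $O\{\sqrt{\varphi\log\operatorname{vol}(C)}\}$ in expected time $k^{1+o(1)}$.*

Finally, consider the 2-norm flow diffusion of Fountoulakis et al. (2020), which Chen et al. (2021) solve in time nearly linear in the size of the whole graph. Given source masses $\Delta\ge0$ with $2\le\|\Delta\|_1<\operatorname{vol}(V)$, its potential $f^*$ minimizes $\frac12f^{\rm T}Lf-f^{\rm T}(\Delta-d)$ over $f\ge0$.

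**Corollary 5.** *After reading the nonzero entries of $\Delta$, one can compute $f$ with $\|D(f^*-f)\|_1\le\delta$ in expected time $\|\Delta\|_1^{1+o(1)}\log(1/\delta)$.*

## 5. Discussion

This article shows that finding the support in an obstacle problem costs little more than solving a linear system on that support. The guarantees are asymptotic and count arithmetic operations. We have not studied finite-precision or empirical performance. Since the linear solver is used only through a checkable residual bound, any practical solver can be substituted without affecting correctness.

It remains open whether $\Gamma$ can be made polylogarithmic. The loss arises because each recursive call starts with a fresh active set and may rediscover nodes that its parent already knows. Another direction is to allow two obstacles, as in stopping games, or several actions per state. In those problems nodes can leave the active set or change their transitions, so exit times are no longer monotone and a different measure of progress would be needed.

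## Appendix

### Proof for Theorem 1

The map $T(x)=(b+P^{\rm T}x)_+$ is monotone and satisfies $|T(x)-T(y)|\le P^{\rm T}|x-y|$ entrywise. Since $P$ has spectral radius below one, the iterates of $T$ converge from every starting point to a unique fixed point $x^*$. This vector is admissible, its residual is nonpositive, and its residual vanishes on $S^*$. In particular, its active set is $S^*$.

(a) Admissibility gives $T(z)=(z+r)_+=z+r_+\ge z$. The iterates from $z$ therefore increase to $x^*$, which proves the first claim. The vector $y=x^*-z$ is nonnegative and supported on $S^*$, and it satisfies $(My)_v=r_v$ for $v\in S^*$. Hence

$$
\|y\|_1=\mathbf 1^{\rm T}(I-P_{S^*,S^*}^{\rm T})^{-1}r_{S^*}=\langle\tau_{S^*},r\rangle\le H\|r_+\|_1.
$$

(b) The vector $b_+-Mz$ is at least $r$. It is nonnegative on the support of $z$ by admissibility, and elsewhere because $-Mz\ge0$ there. Thus $r_+\le b_+-Mz$, and

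$$
\langle r_+,f\rangle\le\langle b_+,f\rangle-\langle z,f-Pf\rangle\le\langle b_+,f\rangle.
$$

Taking $f=\mathbf 1$ gives the last claim.

(c) The new residual $r'=r-Mw$ is nonnegative on the support of $w$, and is at least $r$ elsewhere. So $z+w$ is admissible. A node with $r_v>0$ has either $w_v>0$ or $r'_v>0$, and hence stays active. The remaining inclusions follow from the definition of the active set.

(d) On $U'$ we have $r-Mw\ge\theta d>0$. This gives the first two claims. Applying (b) to $r$ and $w$ yields

$$
\theta\operatorname{vol}(U')\le\|(r-Mw)_+\|_1\le\|r_+\|_1. \qquad\square
$$

### Proof for Theorem 2

Write $M_U=I-P_{U,U}^{\rm T}$ and $\beta=\zeta\|\nu\|_1/(2|U|)$. Since $U\subseteq S^*$, the row and column sums of $M_U^{-1}$ are at most $|U|H$. The vector $\nu_U-\beta\mathbf 1$ has Euclidean norm at most $2\|\nu\|_1$. Applying the linear solver to it with $\xi=\zeta/(4|U|)$ gives $y$ with

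$$
0\le\nu_U-M_Uy\le2\beta\mathbf 1.
$$

Set $w=y_+$ and $e=\nu_U-M_Uw$, both extended by zero outside $U$.

If $y_v>0$, then $(M_Uw)_v\le(M_Uy)_v\le\nu_v$. Otherwise $(M_Uw)_v\le0\le\nu_v$. Thus $e\ge0$. Since $\mathbf 1^{\rm T}M_U\ge0$ and $w\ge y$,

$$
\|e\|_1\le\mathbf 1^{\rm T}(\nu_U-M_Uy)\le\zeta\|\nu\|_1.
$$

On $U$ we have $r=\nu$, so the new residual there is $e$, and $w$ is admissible for $r$. On $\bar U$ we have $r\le0$. Since $w_U=M_U^{-1}(\nu_U-e_U)\le M_U^{-1}\nu_U$, the new residual on $\bar U$ is at most $P_{U,\bar U}^{\rm T}w_U\le E_U^{\rm T}\nu$. $\square$

### Proof for Theorem 3

Add a cemetery state that receives the killed mass and at which all exit times are zero. On $U$ we have $\tau_U=\mathbf 1+P\tau_U$. Jensen's inequality then gives $P\phi_U\le\log(1+P\tau_U)\le\phi_U$ on $U$.

Let $Y$ be the first state outside $U$ visited by the walk from $v$, possibly the cemetery. By the strong Markov property,

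$$
\tau_{U'}(v)=\tau_U(v)+\mathbb E\,\tau_{U'}(Y).
$$

For $a\ge1$ and $t\ge0$,

$$
(1+a+t)^2-2(1+a)(1+t)=a^2+t^2-1\ge0.
$$

Use Jensen's inequality, followed by this bound with $a=\tau_U(v)$ and $t=\tau_{U'}(Y)$. We obtain

$$
2\phi_{U'}(v)\ge2\,\mathbb E\log\{1+\tau_U(v)+\tau_{U'}(Y)\}\ge1+\phi_U(v)+\mathbb E\,\phi_{U'}(Y).
$$

The last expectation is $(E_U\phi_{U'})(v)$. Rearranging gives (6). $\square$

### Proof for Theorem 4

We use induction on $\ell$. For $\ell=0$, the vector $z=b_+$ has residual $P^{\rm T}b_+\ge0$ on its support, and $\|z\|_1=\mu$. The case $\mu=0$ is also immediate. Assume now that $\ell\ge1$ and $\mu>0$.

*Admissibility and validity.* Suppose the current $z$ is admissible, so that $\|r_+\|_1\le\mu$. Apply Theorem 1(d) to the exact solution of the problem for $r-\theta d$. Together with Theorem 1(a), this shows that $S^*(r-\theta d)\subseteq S^*(b)$, and that $S^*(r-\theta d)$ has volume at most $\mu/\theta=K/q$. A recursive call in Step 2 is therefore valid.

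By induction and Theorem 1(d), that call returns a vector admissible for $r$. Step 3 does the same by Theorem 2. By Theorem 1(c), $z$ stays admissible, and its active set grows within $S^*(b)$.

*Fast-forwarding steps.* Suppose the call makes at least $J$ such steps. Let $U_j$ and $\nu_j$ be the active set and the excess just before the $j$th. Put

$$
\phi_j=\phi_{U_j},\qquad\Psi_j=\langle\nu_j,\phi_j\rangle.
$$

Then $0\le\phi_1\le\cdots\le\phi_J\le\Lambda$. Since the tests in Steps 1 and 2 both failed,

$$
\|\nu_j\|_1>\mu/2,\qquad\|(\nu_j-\theta d)_+\|_1\le\zeta\mu. \tag{9}
$$

Fix $j<J$, and let $\sigma_j$ be the excess just after the $j$th step. The sum of the updates made between this step and the next is admissible for the residual just after the $j$th step. It is supported on $U_{j+1}$, where $P\phi_{j+1}\le\phi_{j+1}$ by Theorem 3. Theorems 1(b) and 2 thus give

$$
\Psi_{j+1}\le\langle\sigma_j,\phi_{j+1}\rangle\le\langle\nu_j,E_{U_j}\phi_{j+1}\rangle+\Lambda\zeta\mu. \tag{10}
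$$

Apply (6) with $U=U_j$ and $U'=U_{j+1}$, multiply by $\nu_j(v)$, and sum over $v\in U_j$. Using (10) and then the second part of (9),

$$
\begin{aligned}
\|\nu_j\|_1&\le2\langle\nu_j,\phi_{j+1}-\phi_j\rangle+\Psi_j-\Psi_{j+1}+\Lambda\zeta\mu\\
&\le2\theta\langle d,\phi_{j+1}-\phi_j\rangle+\Psi_j-\Psi_{j+1}+3\Lambda\zeta\mu.
\end{aligned}
$$

The left side exceeds $\mu/2$, and $3\Lambda\zeta\mu=\mu/4$. Sum over $j<J$. Since $\phi_J$ vanishes outside $U_J$ and $\operatorname{vol}(U_J)\le K$,

$$
(J-1)\mu/4\le2\theta\langle d,\phi_J\rangle+\Psi_1\le2\theta K\Lambda+\mu\Lambda=(2q+1)\mu\Lambda.
$$

As $q\ge2$ and $\Lambda\ge1$, it follows that $J\le11q\Lambda$.

*Recursive calls.* Let $\omega=\|(r-\theta d)_+\|_1$, which never exceeds $\mu$. A recursive call starts with $\omega>\zeta\mu$, and by Theorem 1(b) it does not increase $\omega$. By induction, it either halves $\omega$ or adds at least $q^{\ell-1}\zeta\mu$ to $\|z\|_1$.

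There are at most $\lceil\log(1/\zeta)\rceil$ calls of the first kind in any stretch without a fast-forwarding step. There are at most $\lceil q/\zeta\rceil$ calls of the second kind in total, because (7) holds after that many. The number of recursive calls is therefore at most

$$
(11q\Lambda+1)\lceil\log(12\Lambda)\rceil+\lceil12q\Lambda\rceil=O(q\Lambda^2).
$$

The call thus terminates, and it can do so only through (7). $\square$

### Proof for Theorem 5

Set

$$
R=\min(K,H),\qquad q=2^{\lceil\sqrt{\log R\,\log\log H}\,\rceil},\qquad\ell_0=\lfloor\log_qH\rfloor+1.
$$

Starting from $z=0$, add $\mathrm{Halve}(b-Mz,K,\ell_0)$ to $z$ a total of $\lceil\log(H/\delta)\rceil$ times.

*Accuracy.* Let $r=b-Mz$ be the residual before one of these calls. By Theorem 1(a) and (c), $S^*(r)\subseteq S^*(b)$, so the call is valid. Its output $w$ satisfies $z+w\le x^*$. If $r_+\ne0$, then

$$
\|w\|_1\le\|x^*-z\|_1\le H\|r_+\|_1<q^{\ell_0}\|r_+\|_1.
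$$

The second alternative in (7) is therefore impossible, and the call halves the excess. The final excess has mass at most $\delta\|b_+\|_1/H$, and Theorem 1(a) gives the stated bounds. Every active set in the recursion lies in $S^*(b)$, and rows of $P$ are read only at active nodes.

*Cost of one iteration.* A call at depth $t$ has volume parameter $K_t=K/q^t$. It receives the list of positive entries of its input from its parent, and stores its own $z$ and $Mz$ sparsely in search trees. Any other entry of its input is evaluated by one lookup in each ancestor.

The support of $z$ has volume at most $K_t$, so $Mz$ has $O(K_t)$ nonzero entries. A positive residual can occur only at one of these nodes or at a positive entry of the input, of which there are at most $K_t$. Together with Theorem 2, this shows that one iteration takes expected time $K_t\log^{O(1)}(KH)$, excluding recursion. The same bound holds for a call with $\ell=0$.

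*Total cost.* A recursive call has a nonempty active set, so $K_t\ge1$. Also $t\le\ell_0$, and hence $t\le1+\log_qR$. By Theorem 4, each call has at most $C_0q\Lambda^2$ iterations, for an absolute constant $C_0\ge2$. One outermost call therefore has expected cost at most

$$
\sum_{0\le t\le1+\log_qR}(C_0q\Lambda^2)^{t+1}\frac K{q^t}\log^{O(1)}(KH)
\le Kq\,(C_0\Lambda^2)^{\log_qR}\log^{O(1)}(KH).
$$

Since $\log(C_0\Lambda^2)=O(\log\log H)$, our choice of $q$ makes this $K\,\Gamma(K,H)$. Multiplying by $\lceil\log(H/\delta)\rceil$, and absorbing a factor $O(\log H)$ into $\Gamma$, completes the proof. $\square$

### Proof for Theorem 6

The row and column sums of $(I-A^{\rm T})^{-1}$ are at most $n\kappa$. Apply the linear solver to $A^{\rm T}$, with right-hand side $\frac32\mathbf 1$ and $\xi=1/(3\sqrt n)$. This gives $y$ with

$$
\mathbf 1\le y-A^{\rm T}y\le2\cdot\mathbf 1.
$$

Since $(I-A^{\rm T})^{-1}\ge I$ entrywise, we have $y\ge\mathbf 1$. We also have $\|y\|_1\le2n\kappa$.

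Put $Y=\operatorname{diag}(y)$, $P=Y^{-1}A^{\rm T}Y$ and $b=Ya$. Row $v$ of $P$ sums to

$$
(A^{\rm T}y)_v/y_v\le1-1/y_v\le1-1/(2n\kappa).
$$

Let $d_v$ be one plus the number of nonzero entries in that row. Then (4) holds with $K=m+n$ and $H=2n\kappa$.

The substitution $x=Yw$ turns $w=(a+Aw)_+$ into (1), which gives existence and uniqueness. Moreover, $\|b_+\|_1\le2n\kappa\|a\|_\infty$. Apply Theorem 5 with accuracy $\delta/(2n\kappa)$, and return $w=Y^{-1}z$. The error bound follows from $y\ge\mathbf 1$, and the inequality on the support of $w$ is the admissibility of $z$. The running time is (8), since $\log K=O(\log n)$. $\square$

### Proof for Corollary 1

Let $u^*$ solve (2). Then $w^*=u^*-g$ solves $w=(a+Qw)_+$ with $a=c+Qg-g$, and $\|a\|_\infty\le3$. Apply Theorem 6 with accuracy $\delta/3$ and set $u=g+w$. This gives $0\le u^*-u\le\delta\mathbf 1$.

Consider the rule that continues exactly on the support $C$ of $w$, and let $u^C$ be its value. Outside $C$ we have $u^C=g=u$. On $C$ we have $u^C=c+Qu^C$ and $u\le c+Qu$. Hence $(I-Q_{C,C})(u^C-u)_C\ge0$. The inverse of $I-Q_{C,C}$ is nonnegative, so $u^C\ge u\ge u^*-\delta\mathbf 1$. $\square$

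### Proof for Corollary 2

Use (3) with $\rho=\varepsilon/2$. Exit times are at most $1/\alpha$. Theorem 1(d), applied with residual $s$ and $\theta=\rho$, gives $\operatorname{vol}(S^*)\le1/\rho$. Since $\|b_+\|_1\le1$, Theorem 5 provides an admissible $z$ with $\|r_+\|_1\le\varepsilon/2$.

Let $t=s-Mz=r+\rho d$. It is nonnegative on the support of $z$ by admissibility, and elsewhere because $-Mz\ge0$ there. Since $d\ge\mathbf 1$, it is at most $\varepsilon d$. Finally, $\alpha z=\operatorname{pr}_\alpha(s-t)$. The running time follows from Remark 2. $\square$

### Proof for Corollary 3

Let $x^*$ solve (1) under (3), and put $u^*=\alpha D^{-1/2}x^*$. The matrix in the quadratic term of $F$ is $N=D^{-1/2}MD^{1/2}$, whose eigenvalues lie in $[\alpha,1]$. The gradient of the smooth part of $F$ at $u^*$ is $\alpha D^{-1/2}(Mx^*-s)$.

The entry $(Mx^*-s)_v$ equals $-\rho d_v$ on $S^*$ and lies in $[-\rho d_v,0]$ elsewhere. Thus zero is a subgradient of $F$ at $u^*$, and $u^*$ is the minimizer.

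As in the previous proof, $\operatorname{vol}(S^*)\le1/\rho$ and exit times are at most $1/\alpha$. Take $z$ from Theorem 5 and put $u=\alpha D^{-1/2}z$. Both $u$ and $u^*$ are nonnegative and supported on $S^*$, so the first-order terms cancel and

$$
F(u)-F(u^*)=\tfrac12(u-u^*)^{\rm T}N(u-u^*)\le\tfrac12\|z-x^*\|_1^2\le\delta. \qquad\square
$$

### Proof for Corollary 4

We use the following result of Andersen et al. (2007). Suppose $C$ has conductance at most $\alpha/10$ and $\operatorname{vol}(C)\le\operatorname{vol}(V)/2$. Then $C$ has a subset of at least half its volume with this property: for any seed in the subset and any $\varepsilon$-approximate PageRank vector $p$ with $\varepsilon\le1/\{10\operatorname{vol}(C)\}$, ordering the support of $p$ by decreasing $p_v/d_v$ gives a prefix of conductance $O\{\sqrt{\alpha\log\operatorname{vol}(C)}\}$.

Take $\alpha=10\varphi$ and $\varepsilon=1/(10k)$. The graph is connected, so $\varphi\ge1/k$. In the proof of Corollary 2 we then have $K=O(k)$ and $H=O(k)$, and Theorem 5 takes time $k^{1+o(1)}$. Examining all prefixes takes $O(k\log k)$ further time. $\square$

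### Proof for Corollary 5

Put $P=D^{-1}B$, $b=\Delta-d$, $x^*=Df^*$ and $K=\|\Delta\|_1$. The optimality conditions for $f^*$ are exactly (1). The vector $\Delta-Mx^*$ is nonnegative, sums to $K$, and equals $d$ on $S^*$. Hence $\operatorname{vol}(S^*)\le K$, and in particular $S^*\ne V$.

The expected number of visits to $v$ before leaving $S^*$ is at most $d_v$ times the effective resistance from $v$ to $V\setminus S^*$. That resistance is at most $|S^*|$, by comparison with a shortest path. Summing over $v\in S^*$ gives $\tau_{S^*}\le K^2$.

Here $P$ has spectral radius one, so let $P'$ be obtained by setting its rows outside $S^*$ to zero. Then $P'$ has spectral radius below one, and $x^*$ solves (1) for $P'$. Apply Theorem 5 to $P'$, with $H=K^2$ and accuracy $\delta/K$. The algorithm reads only rows in $S^*$, so running it on $P$ produces the same execution. Return $f=D^{-1}z$. $\square$
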